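\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
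\newcommand{\eps}{\varepsilon}

\title[Ricci pinching without collapsing]{The First Betti Number and Fibrations of Noncollapsed Almost Ricci-Flat Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yamaguchi conjectured that a closed $n$-manifold $M$ of almost nonnegative Ricci curvature fibers over a torus of dimension $b_1(M)$. Anderson's counterexamples collapse. We show that the conjecture fails even for noncollapsed almost Ricci-flat manifolds. In particular, there is a closed $6$-manifold with fundamental group $\Z^2$ and nonzero Euler characteristic which carries metrics with
\[
\diam=1,\qquad \vol\ge v>0,\qquad |\Ric|\to0 .
\]
We also find the exact range in which a volume bound restores the conjecture. For $n\ge4$ and $b_1\ge1$, it is $b_1\ge n-1$ under the condition $\Ric\ge-\delta$. Under the condition $|\Ric|\le\delta$ it is $b_1\ge n-3$, except that the case $(n,b_1)=(5,1)$ is left open. Finally, we disprove a conjecture of Huang, Huang, Wang and Zhu on the generalized Reifenberg condition.
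\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected Riemannian $n$-manifold, scaled so that $\diam(M)=1$. If $\Ric_M\ge0$, then harmonic $1$-forms are parallel, and the Albanese map makes $M$ a fiber bundle over the torus $T^{b_1(M)}$. It is a classical problem to decide how much of this survives the pinching condition
\begin{equation}\label{one}
\Ric_M\ge-\delta .
\end{equation}
For small $\delta$ one still has $b_1(M)\le n$, by Gromov \cite{Gr81} and Gallot \cite{Ga83}, and equality holds only for tori \cite{Col97,CC97}. Yamaguchi \cite{Y88} obtained the fibration under an upper bound on sectional curvature, and conjectured that \eqref{one} alone is enough. Anderson \cite{An92} disproved this for $n\ge4$, by examples which even satisfy
\begin{equation}\label{two}
|\Ric_M|\le\delta .
\end{equation}
In the positive direction, H.~Huang, X.-T.~Huang, J.~Wang and X.~Zhu recently proved the following.

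\begin{theorem}[\cite{HHWZ}]\label{thm:HHWZ}
If $\sec_M\ge-\kappa$ and \eqref{one} holds with $\delta=\delta(n,\kappa)$, then $M$ fibers over $T^{b_1(M)}$.
\end{theorem}

See \cite{Wa26} for fibrations over nilmanifolds under the same hypotheses, and \cite{JY26} for fiber bundle theorems for Alexandrov spaces.

Anderson's examples are obtained by surgery on a very short circle, so both they and their universal covers collapse. This leaves a basic question: can the sectional curvature bound in Theorem \ref{thm:HHWZ} be traded for a lower bound on volume? The most favorable setting is that of noncollapsed manifolds satisfying \eqref{two}. Their limits are smooth outside a set of codimension four \cite{CN15}, and in dimension four there are rigidity theorems of Kapovitch and Lott \cite{KL19}. Our main result is that the answer is negative even in this setting.

\begin{mainthm}\label{A}
Let $n\ge6$ and $1\le b\le n-4$. There exist $v>0$ and a closed $n$-manifold $M$ with $b_1(M)=b$ such that:
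\begin{enumerate}
\item for every $\delta>0$, $M$ has a metric with $\diam=1$, $\vol\ge v$ and $|\Ric|\le\delta$;
\item no finite cover $M'$ of $M$, including $M$ itself, fibers over $T^{b_1(M')}$.
\end{enumerate}
If $n=6$, then $\chi(M)\neq0$, so no finite cover of $M$ fibers over a circle.
\end{mainthm}

Here ``fibers over'' refers to any locally trivial topological bundle. With only a lower Ricci bound, the failure occurs in a larger range.

\begin{mainthm}\label{B}
Let $n\ge4$ and $1\le b\le n-2$. There exist $v>0$ and a closed $n$-manifold $M$ with $b_1(M)=b$ such that:
\begin{enumerate}
\item for every $\delta>0$, $M$ has a metric with $\diam=1$, $\vol\ge v$ and $\Ric\ge-\delta$;
\item no finite cover of $M$ fibers over a circle.
\end{enumerate}
\end{mainthm}

The upper bounds on $b$ are sharp. This is a direct consequence of known regularity theory, which we record as follows.

\begin{prop}\label{pos}
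Given $n$ and $v>0$, there is $\delta>0$ with the following property. Let $M$ be a closed $n$-manifold of diameter $1$ such that unit balls in its universal cover have volume at least $v$. Suppose that \eqref{one} holds and $b_1(M)\ge n-1$, or that \eqref{two} holds and $b_1(M)\ge n-3$. Then the Albanese map of $M$ is a smooth fiber bundle.
\end{prop}

\begin{cor}
Fix $n\ge4$ and $1\le b\le n$. Consider the assertion that for every $v>0$ there is $\delta>0$ such that all $\delta$-pinched closed $n$-manifolds with $\diam=1$, $\vol\ge v$ and $b_1=b$ fiber over $T^b$.
\begin{enumerate}
\item For the pinching \eqref{one}, it holds if and only if $b\ge n-1$.
\item For the pinching \eqref{two} and $(n,b)\ne(5,1)$, it holds if and only if $b\ge n-3$.
\end{enumerate}
\end{cor}

We have not been able to decide the remaining case.

\begin{prob}
Does a noncollapsed almost Ricci-flat $5$-manifold with $b_1=1$ fiber over a circle?
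\end{prob}

There is another way to weaken the sectional curvature bound. The generalized Reifenberg condition of \cite{HH24} asks that almost splitting at one scale persist at all smaller scales; see Section \ref{sec:GRC}. Suppose that $M$ has $\Ric\ge-1$ and is close to a lower-dimensional manifold $N$. It is shown in \cite{HHWZ} that if the \emph{local universal covers} of $M$ satisfy this condition, then $M$ fibers over $N$ and the fiber $F$ fibers over $T^{b_1(F)}$. At the end of Section 5 of that paper, it is conjectured that the condition on $M$ itself suffices. This is not so.

\begin{mainthm}\label{C}
There is a sequence of closed $7$-manifolds $M_i$ with $\Ric\ge-1$, converging to a circle $N$ of any prescribed length at least $10$, such that:
\begin{enumerate}
\item all $M_i$ satisfy the $(\Phi_0,1;1,0)$-generalized Reifenberg condition with the same $\Phi_0$;
\item if a fiber bundle $M_i\to N$ is a sufficiently good Gromov--Hausdorff approximation, then its fiber has $b_1=1$ and does not fiber over a circle.
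\end{enumerate}
\end{mainthm}

We now describe the proofs. The $6$-manifold of Theorem \ref{A} desingularizes $B\times(T^4/\pm1)$, where $B$ is a flat surface. Near one component of the singular set it is the hypersurface
\[
z_1^2+z_2^2+z_3^2=\eps^4q(w),\qquad w\in B,
\]
where $q\colon B\to\C$ is a smooth function with zeros. Each zero is a critical point of the projection to $B$, and contributes $-1$ to the Euler characteristic. Near a zero we use the nonflat Calabi--Yau metric on $\C^3$ of Li \cite{Li19a}, Conlon--Rochon \cite{CR21} and Sz\'ekelyhidi \cite{Sz19}. Li \cite{Li19b} used it in the same way for holomorphic Lefschetz fibrations.

Away from the zeros we have a family of Eguchi--Hanson spaces, as in the special holonomy constructions of Joyce--Karigiannis \cite{JK21}. In those constructions the family must satisfy an elliptic equation. Our $q$ cannot be holomorphic, and it creates a Ricci error of size one, however small $\eps$ is. The error pairs nontrivially with the kernel of the Lichnerowicz Laplacian, so it has no decaying correction. By Biquard's computation \cite{Bi13}, a correction of quadratic growth can cancel this pairing. The point is that quadratic growth is exactly the rate at which a logarithmic cutoff costs arbitrarily little in the $L^\infty$ norm of the Ricci tensor. Thus \emph{every} smooth family of Eguchi--Hanson spaces of the above form can be made almost Ricci-flat (Proposition \ref{adiabatic}).

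Theorem \ref{B} inserts topology at a point of a conical edge. This idea is due to Menguy \cite{Me00}, and we use the cone deformations of Colding--Naber \cite{CoN13}. What has to be added is a transition from a flat product to a strictly positive cone with small Ricci error. Theorem \ref{C} combines a warped product of Kasue--Washio type \cite{KaW90} with Sha--Yang surgery \cite{SY91}.

The paper is organized as follows. Section \ref{sec:pre} collects the model metrics and the results we quote. Section \ref{sec:fam} treats families of Eguchi--Hanson spaces. Theorems \ref{A} and \ref{B} are proved in Sections \ref{sec:A} and \ref{sec:B}, Proposition \ref{pos} in Section \ref{sec:pos}, and Theorem \ref{C} in Section \ref{sec:GRC}.

\section{Preliminaries}\label{sec:pre}

\subsection{The linearized Ricci tensor}
For a symmetric $2$-tensor $h$, put $\beta h=\dv h-\frac12d\tr h$ and $\LL h=\nabla^*\nabla h-2\mathring Rh$. We write $L_V$ for the Lie derivative. On a Ricci-flat manifold,
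\begin{equation}\label{lin}
2D\Ric(h)=\LL h+L_{(\beta h)^\sharp}g,\qquad \beta\LL=\nabla^*\nabla\beta .
\end{equation}
For any metric $g$ and $|h|\le\frac12$,
\begin{equation}\label{quad}
|\Ric_{g+h}-\Ric_g-D\Ric_g(h)|\le C\big(|h||\nabla^2h|+|\nabla h|^2+|\Rm||h|^2\big).
\end{equation}

\subsection{The Eguchi--Hanson family}
On $\C^3$ put
\[
f(z)=z_1^2+z_2^2+z_3^2,\qquad \psi=(|z|^2+|f|)^{1/2},\qquad r=(2\psi)^{1/2},\qquad Q_y=f^{-1}(y).
\]
Let $g_y$ be the metric on $Q_y$ with K\"ahler form $\ddb\psi$. For $y\ne0$ this is the Ricci-flat Eguchi--Hanson metric on $Q_y\cong T^*S^2$, and $\Delta\psi=4$; see \cite{Li19a}. The space $(Q_0,g_0)$ is the flat cone $\R^4/\pm1$, on which $r$ is the distance from the vertex. Multiplication by $\lambda\in\C^*$ maps $Q_y$ to $Q_{\lambda^2y}$, and multiplies $\psi$ and the metric by $|\lambda|$.

The map
\begin{equation}\label{Phi}
\Phi_y(x)=x+\frac{y\,\bar x}{2|x|^2}
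\end{equation}
is a diffeomorphism from $\{x\in Q_0:2|x|^2>|y|\}$ onto the complement of the sphere $\{|z|^2=|y|\}$ in $Q_y$. It satisfies
\[
\Phi_{\lambda^2y}(\lambda x)=\lambda\Phi_y(x),\qquad \psi(\Phi_y(x))=|x|+\frac{|y|}{2|x|}.
\]
We use $\Phi_y$ as a coordinate at infinity. The notation $S=O(r^{-a})$ means that $|\nabla^mS|\le C_mr^{-a-m}$ for all $m$. When $S$ depends on parameters, the same is required of all its derivatives in the parameters, locally uniformly.

Over $\C^*$, call a vector \emph{horizontal} if it is orthogonal to the fiber of $f$ with respect to the form $\ddb\psi$. If $X$ is the horizontal lift of a vector field on $\C^*$, its local flow maps fibers to fibers. So $L_Xg_y$ is a well-defined tensor on $Q_y$.

\begin{lem}\label{family}
\begin{enumerate}
\item The tensor $L_Xg_y$ is trace-free, divergence-free, and annihilated by $\LL$.
\item In the coordinates $(y,x)$, $y\ne0$, we have $g_y=g_0+O(r^{-4})$. The horizontal lift of a coordinate field $\partial$ on $\C^*$ is $\partial+A$, with $A$ vertical and $A=O(r^{-3})$. The value of $\ddb\psi$ on two such lifts is $O(r^{-2})$.
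\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $Z$ generate $z\mapsto e^tz$. Then $Z\psi=\psi$ and $(JZ)\psi=0$, so Cartan's formula gives $\iota_{JZ}\ddb\psi=-\frac12d\psi$. Hence the vertical parts of $Z$ and $JZ$ are $\frac12\nabla\psi$ and $\frac12J\nabla\psi$, with gradients taken in the fiber. The horizontal parts span the horizontal plane, and the corresponding tensors are
\[
g_y-\tfrac12L_{\nabla\psi}\,g_y\qquad\text{and}\qquad-\tfrac12L_{J\nabla\psi}\,g_y .
\]
They are trace-free because $\dv\nabla\psi=4$ and $\dv J\nabla\psi=0$. On a Ricci-flat manifold, $\dv L_Vg=-\nabla^*\nabla V^\flat+d\dv V$. Both $\nabla\psi$ and $J\nabla\psi$ are killed by $\nabla^*\nabla$, so the tensors are divergence-free. They lie in the kernel of $D\Ric$, and hence in that of $\LL$ by \eqref{lin}.

(2) Write $y=e^s$ locally, and first restrict to $\frac12\le|x|\le2$ and small $|y|$. The embedding $(s,x)\mapsto(s,\Phi_y(x))\in\C\times\C^3$ differs from the inclusion of $\C\times Q_0$ by at most $C_m|y|$ in every $C^m$ norm. The same holds for $\psi-|x|$. So in these coordinates $\ddb\psi$ differs from the pullback of the K\"ahler form of $g_0$ by at most $C_m|y|$. Now rescale by $\lambda=|x|$. This replaces $y$ by $y/|x|^2$, which is of order $r^{-4}$, and rescales lengths in the fiber by a factor comparable to $r$. The three estimates follow.
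\end{proof}

\subsection{The Lichnerowicz Laplacian of the Eguchi--Hanson metric}
For imaginary quaternions $a,b$, define a field of endomorphisms of $\HH=\R^4$ by
\[
h_{a,b}(x)\,v=x\,a\,\bar x\,v\,b .
\]
It is symmetric, trace-free and even in $x$. Let $e_\mu$ be the standard basis of $\HH$. We have $\sum e_\mu a\bar e_\mu=0$ and $\sum e_\mu pe_\mu=-2\bar p$, and the map $v\mapsto pvp'$ has trace $4\operatorname{Re}p\operatorname{Re}p'$. These identities give
\begin{equation}\label{hab}
\Delta h_{a,b}=0,\qquad \dv h_{a,b}=6\,xab,\qquad \langle h_{a,b},h_{a',b'}\rangle=4|x|^4\langle a,a'\rangle\langle b,b'\rangle .
\end{equation}
The next statement is the standard Fredholm theory in weighted spaces \cite{Ba86}, together with the description of the kernel in \cite{Bi13}; see also \cite{BK17}.

\begin{prop}\label{fredholm}
Let $E=Q_y$ with $y\ne0$.
\begin{enumerate}
\item If $S=O(r^{-3})$ is a function or a $1$-form on $E$, then $\nabla^*\nabla u=S$ has a solution $u=O(r^{-1})$.
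\item The decaying solutions of $\LL o=0$ form a $3$-dimensional space $\{o_b:b\in\operatorname{Im}\HH\}$. For a suitable isometry $Q_0\cong\HH/\pm1$,
\[
o_b=r^{-6}h_{\mathbf i,b}+O(r^{-5}).
\]
\item If $S=O(r^{-3})$ is a symmetric $2$-tensor and $\int_E\langle S,o_b\rangle=0$ for all $b$, then $\LL h=S$ has a solution $h=O(r^{-1})$.
\end{enumerate}
\end{prop}

Here $o_b$ is the composition of the $L^2$ harmonic anti-self-dual form with a parallel self-dual form.

\subsection{The Calabi--Yau metric on $\C^3$}
Put
\[
\varrho=\big(|f|^2+(|z|^2+1)^{1/2}\big)^{1/2},\qquad \phi_\infty=\tfrac12|f|^2+(|z|^2+\varrho)^{1/2}.
\]

\begin{theorem}[\cite{Li19a,CR21,Sz19}; for the estimate see {\cite[Section 2]{Li19b}}]\label{Li}
There is a smooth function $\phi'$ on $\C^3$ such that $\ddb(\phi_\infty+\phi')$ is a complete Ricci-flat K\"ahler metric. For every $\sigma<1$ and $m\ge0$, outside a compact set,
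\[
|\nabla^m\phi'|\le C_{\sigma,m}\,\varrho^{-\sigma}\,|z|^{-m/2}.
\]
\end{theorem}

The derivatives may be measured with this metric or with $\ddb\phi_\infty$. The bound is the weighted H\"older estimate of \cite{Li19b} written out, $|z|^{1/2}$ being the local regularity scale. We only use $\sigma=\frac12$.

\subsection{Gluing in positive Ricci curvature}
The following facts are used only for Theorems \ref{B} and \ref{C}.

\begin{theorem}\label{glue}
\begin{enumerate}
\item \cite{Pe97} Glue two manifolds with $\Ric>0$ along an isometry of compact boundaries. If the sum of the second fundamental forms is positive definite, then the metric can be smoothed in an arbitrarily small neighborhood of the seam, keeping $\Ric>0$.
\item \cite{Pe97,Bu20} Let $N^4=\C P^2$, and $N^n=S^2\times S^{n-2}$ for $n\ge5$. The complement of an open ball in $N^n$ has a metric with $\Ric>0$ whose boundary is round and strictly convex.
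\item \cite{Wr02} A metric with $\Ric>0$ can be changed near a given point, keeping $\Ric>0$, so that it has constant positive curvature near that point.
\item \cite{SY91} Let $D$ be a small ball in a round $4$-sphere. For small $\mu>0$, there is a metric with $\Ric>0$ on $S^3\times D^3$ which agrees near the boundary with the product $D\times S^2(\mu)$.
\end{enumerate}
\end{theorem}

\section{Almost Ricci-flat families of Eguchi--Hanson spaces}\label{sec:fam}

Let $E=Q_y$, $y\ne0$, and let $P=\R^2\times E$ be the Riemannian product. A tensor on $P$ is called \emph{invariant} if it is invariant under the translations of $\R^2$. It is then determined by its values along $\{0\}\times E$.

\begin{lem}\label{dense}
Let $S$ be an invariant symmetric $2$-tensor on $P$ with $S=O(r^{-3})$ and $\beta S=0$. For every $\eta>0$ there is a smooth invariant symmetric $2$-tensor $k$, compactly supported in the $E$ direction, such that
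\[
\sup|D\Ric_P(k)-S|<\eta .
\]
\end{lem}

\begin{proof}
We first solve the equation exactly, allowing quadratic growth. For a trace-free symmetric bilinear form $W$ on $\operatorname{Im}\HH$, put $H=\sum W_{ab}h_{a,b}$, where $a,b\in\{\mathbf i,\mathbf j,\mathbf k\}$. We have $\sum W_{ab}\,ab=-\tr W=0$. So by \eqref{hab}, $H$ is harmonic, trace-free and divergence-free for $g_0$. Let $\tilde H$ be a smooth tensor on $E$ equal to $H$ outside a compact set. Since $g_y-g_0=O(r^{-4})$,
\[
\tilde H=O(r^2),\qquad \LL\tilde H=O(r^{-4}),\qquad \beta\tilde H=O(r^{-3}).
\]
The tensor $H$ is homogeneous of degree $2$, and the leading term of $o_b$ has degree $-4$. Green's formula and \eqref{hab} therefore give
\[
\int_E\langle\LL\tilde H,o_b\rangle=\lim_{R\to\infty}\int_{r=R}\big(\langle H,\nabla_ro_b\rangle-\langle\nabla_rH,o_b\rangle\big)=-24\,\vol(\R P^3)\,W(\mathbf i,b).
\]
The linear form $W(\mathbf i,\cdot)$ can be prescribed arbitrarily. So we can choose $W$ such that the $E\times E$ block of $2S-\LL\tilde H$ is orthogonal to every $o_b$.

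On invariant tensors, $\LL$ acts block by block. It is the Lichnerowicz Laplacian of $E$ on the $E\times E$ block, and $\nabla^*\nabla$ on the $1$-forms and functions which make up the other blocks. By Proposition \ref{fredholm} there is an invariant $k'=O(r^{-1})$ such that $k_0=\tilde H+k'$ satisfies $\LL k_0=2S$. The form $\beta k_0$ tends to zero at infinity, and $\nabla^*\nabla\beta k_0=2\beta S=0$. It vanishes by the maximum principle. Thus $D\Ric_P(k_0)=S$ by \eqref{lin}.

Now fix a cutoff function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_R=\chi(\log r/\log R)$. Then $r|\nabla\chi_R|+r^2|\nabla^2\chi_R|\le C/\log R$, while $|k_0|\le Cr^2$ and $|\nabla k_0|\le Cr$. Hence
\[
|D\Ric_P(\chi_Rk_0)-S|\le(1-\chi_R)|S|+C|\nabla\chi_R||\nabla k_0|+C|\nabla^2\chi_R||k_0|\le\frac{C}{R^3}+\frac{C}{\log R}.
\]
Take $k=\chi_Rk_0$ with $R$ large.
\end{proof}

Let $(U,g_U)$ be a flat surface and $q\colon U\to\C^*$ any smooth function. The bundle
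\[
\EE=\{(w,z)\in U\times\C^3: f(z)=q(w)\}\longrightarrow U
\]
inherits fiber metrics $g_w:=g_{q(w)}$ and a horizontal distribution from $f$. Let $G$ be the metric on $\EE$ which is $g_U$ on horizontal vectors, $g_w$ on vertical vectors, and makes the two orthogonal. For a symmetric $2$-tensor $k$ on $\EE$, define
\[
k^\eps(X+V,X'+V')=k(X+\eps V,X'+\eps V'),
\]
where $X,X'$ are horizontal and $V,V'$ are vertical. Thus $G^\eps$ is obtained from $G$ by shrinking the fibers by the factor $\eps$, and $|k^\eps|_{G^\eps}=|k|_G$.

\begin{prop}\label{adiabatic}
Let $K\subset U$ be compact and $\eta>0$. There is a smooth, compactly supported symmetric $2$-tensor $k$ on $\EE$ such that, for all small $\eps$, the metric $(G+\eps^2k)^\eps$ satisfies $|\Ric|\le\eta$ on all fibers over $K$.
\end{prop}

\begin{proof}
Fix $w_0\in U$ and flat coordinates $w^1,w^2$ near it. Trivialize $\EE$ near $w_0$ with fiber $E=Q_{q(w_0)}$, so that outside a compact subset of $E$ the trivialization is the one given by \eqref{Phi}. The horizontal lifts are $\partial_{w^i}+A_i$. By Lemma \ref{family},
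\begin{equation}\label{decay}
\partial_{w^i}g_w=O(r^{-4}),\qquad A_i=O(r^{-3}).
\end{equation}
In the coordinates $s=(w-w_0)/\eps$,
\begin{equation}\label{ghat}
\eps^{-2}G^\eps=|ds|^2+g_{w}\big(dx-\eps A_i\,ds^i,\;dx-\eps A_j\,ds^j\big),\qquad w=w_0+\eps s .
\end{equation}
The components of this metric are smooth functions of $(\eps,w,x)$, including at $\eps=0$, and $\partial_s=\eps\partial_w$. So the components of its Ricci tensor have an expansion
\[
\eps R_1(w,x)+\eps^2R_2(w,x)+O(\eps^3).
\]
There is no constant term, because at $\eps=0$ we have the Ricci-flat product $P=\R^2\times E$. By \eqref{decay}, all derivatives of the data are bounded on $E$, so the remainder is uniform in $x$. Every term of $R_2$ contains as a factor a derivative, possibly of order zero, of $\partial_wg_w$ or of $A_i$. Hence $R_2=O(r^{-3})$.

We claim that $R_1=0$. The derivative of \eqref{ghat} at $\eps=0$ is
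\[
\dot g=s^i\,\partial_{w^i}g_w-(A_i^\flat\otimes ds^i+ds^i\otimes A_i^\flat).
\]
Adding the Lie derivative of the product metric along $s^iA_i$ turns this into $s^iT_i$, where $T_i=\partial_{w^i}g_w+L_{A_i}g_w$. By Lemma \ref{family}(1), $s^iT_i$ is trace-free, divergence-free and annihilated by $\LL$ on $P$. So $R_1(w_0,\cdot)=D\Ric_P(\dot g)=0$. Since $w_0$ is arbitrary, the claim follows.

Regard $R_2(w_0,\cdot)$ as an invariant tensor on $P$. Derivatives of $R_2(w_0+\eps s,x)$ in $s$ carry a factor $\eps$. Therefore the term of order $\eps^2$ in the contracted Bianchi identity for \eqref{ghat} is
\[
\beta_P\big(R_2(w_0,\cdot)\big)=0 .
\]

Now let $k$ be any smooth, compactly supported symmetric $2$-tensor on $\EE$. Using the horizontal distribution, its restriction $k_w$ to the fiber over $w$ is an invariant tensor on $P_w=T_wU\times Q_{q(w)}$. Passing from $G$ to $G+\eps^2k$ adds $\eps^2k_{w_0}+O(\eps^3)$ to \eqref{ghat} near $s=0$, with derivatives. Scaling back, we obtain
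\begin{equation}\label{expand}
\Ric_{(G+\eps^2k)^\eps}=\big(R_2+D\Ric_{P_w}(k_w)+O(\eps)\big)^\eps
\end{equation}
uniformly over $K$. The case $k=0$ shows that $R_2$ is a globally defined tensor on $\EE$.

For each $w_0\in K$, Lemma \ref{dense} gives a compactly supported tensor along the fiber over $w_0$ with
\[
\sup|R_2+D\Ric_{P_{w_0}}(k_{w_0})|<\eta/2 .
\]
Extend it by the trivialization. The inequality persists on nearby fibers, since $R_2(w,\cdot)$ is continuous in $w$ in the supremum norm. The operator $D\Ric_{P_w}$ is linear and involves no derivatives in $w$. So a partition of unity on $U$ combines finitely many of these tensors into one tensor $k$ satisfying the inequality over all of $K$. The proposition follows from \eqref{expand}.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec:A}

\subsection{The manifold}
Let $B$ be a flat Klein bottle. Choose a smooth function $q\colon B\to\C$ with exactly two zeros, such that $q(w)=w$ in an isometric complex coordinate $w$ on a disc $\{|w|<3\}$ about each zero. To do so, take $B$ large, place the two discs inside one bigger disc, and give their coordinates opposite orientations. The total winding number is then zero, so $q$ extends without further zeros, and we may take $q=1$ outside the bigger disc.

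Let $T^4$ be a flat torus so large that the balls of radius $4$ about its sixteen points of order at most two are embedded and disjoint. In $X=B\times(T^4/\pm1)$, each component of the singular set has a neighborhood $B\times\{x\in Q_0:r<4\}$. Assign the function $q$ to one component and the constant function $1$ to the others. For each component, with its function again denoted by $q$, put
\[
\NN_\eps=\{(w,z)\in B\times\C^3:f(z)=\eps^4q(w)\}.
\]
This is a smooth manifold, since $0$ is a regular value of $q$. For small $\eps$, the map
\begin{equation}\label{emb}
(w,x)\longmapsto\big(w,\Phi_{\eps^4q(w)}(x)\big)
\end{equation}
embeds $B\times\{\frac12\le r\le3\}$ in $\NN_\eps$. Replace $B\times\{r\le3\}\subset X$ by the compact part of $\NN_\eps$ bounded by the image of $\{r=3\}$. We obtain a closed $6$-manifold $M_0$ with a projection $\pi\colon M_0\to B$. Scaling $z$ shows that its diffeomorphism type does not depend on $\eps$.

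\begin{lem}\label{top}
The map $\pi$ is an isomorphism on fundamental groups, and $\chi(M_0)=-2$.
\end{lem}

\begin{proof}
A regular fiber $F$ of $\pi$ is obtained from $T^4/\pm1$ by replacing its sixteen cone neighborhoods with copies of $T^*S^2$. As for the Kummer surface, $F$ is simply connected. There are exactly two critical points, lying over the zeros of $q$, and near each of them $\pi$ has the form $f$. By Lefschetz's local analysis, the preimage of a disc about a zero is homotopy equivalent to $F$ with one $3$-cell attached. It is therefore simply connected, with Euler characteristic $\chi(F)-1$. Over the complement of the two discs, $\pi$ is a bundle. Van Kampen's theorem gives $\pi_1(M_0)\cong\pi_1(B)$, and $\chi(M_0)=\chi(F)\chi(B)-2=-2$.
\end{proof}

\subsection{The metrics}

\begin{prop}\label{six}
There are $D,v_0>0$ such that, for every $\eta>0$, the manifold $M_0$ has a metric with $\diam\le D$, $\vol\ge v_0$ and $|\Ric|\le2\eta$.
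\end{prop}

\begin{proof}
We may assume that $\eta$ is small. We construct a metric on the part $\{r\le4\}$ of each $\NN_\eps$. We treat the component where $q$ has zeros; for the others, Steps 2 and 3 are omitted. Constants $C$ may depend on $\eta$, but not on $\eps$.

\emph{Step 1: away from the zeros.} Let $U=\{q\ne0\}$, and let $K$ be the complement in $B$ of the two discs $\{|w|<1\}$. The map $z\mapsto\eps^2z$ identifies $\EE$ with $\NN_\eps|_U$. It multiplies $r$ by $\eps$, and carries the fiber metrics of $G^\eps$ to the metrics $g_{\eps^4q(w)}$. From now on $r$ denotes the function on $\NN_\eps$.

Proposition \ref{adiabatic} gives a metric $G^\eps+h_1$, with $h_1=\eps^2k^\eps$, satisfying $|\Ric|\le\eta$ over $K$. On the support of $h_1$ we have $C^{-1}\eps\le r\le C\eps$. So, with respect to $G^\eps$,
\begin{equation}\label{h1}
|\nabla^mh_1|\le C\eps^{2-m}\le C\eps\,r^{1-m},\qquad m=0,1,2 .
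\end{equation}

\emph{Step 2: near a zero.} Put $\Lambda=\eps^{-4/3}$. Over $\{|w|<3\}$, the map $(w,z)\mapsto\hat z=\Lambda^2z$ identifies $\NN_\eps$ with an open subset of $\C^3$, and $f(\hat z)=\Lambda w$. Let $g^*$ be the pullback of the metric of Theorem \ref{Li}, multiplied by $\Lambda^{-2}$. It is Ricci-flat, with K\"ahler potential
\begin{equation}\label{pot}
\tfrac12|w|^2+(|z|^2+\eps^4\tilde\varrho)^{1/2}+\Lambda^{-2}\phi'(\hat z),\qquad
\tilde\varrho=\big(|w|^2+(|z|^2+\Lambda^{-4})^{1/2}\big)^{1/2}.
\end{equation}
Here $\varrho(\hat z)=\Lambda\tilde\varrho$.

We compare $g^*$ with $G^\eps$ on $\mathcal A=\{1\le|w|\le2,\ r\le4\}$. On this set $|z|^2\ge|f(z)|\ge\eps^4$, so $r\ge\eps$ and $|z|$ is comparable to $r^2$. By Lemma \ref{family}(2), $G^\eps$ has bounded geometry to all orders at scale $r$ on $\mathcal A$. Moreover $|\nabla^m|z|^2|\le Cr^{4-m}$, and $|\nabla^mw|\le Cr^{1-m}$ for $m\ge1$. There are three differences to estimate.

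First, the K\"ahler metric with potential $\frac12|w|^2+\psi$ has the same fiber metrics and horizontal planes as $G^\eps$. The two metrics differ only by the horizontal part of $\ddb\psi$. By Lemma \ref{family}(2) and scaling, the $m$-th derivatives of this part are at most $C\eps^4r^{-2-m}$.

Second,
\[
(|z|^2+\eps^4\tilde\varrho)^{1/2}-\psi=\frac{\eps^4\,(|z|^2+\Lambda^{-4})^{1/2}}{(\tilde\varrho+|w|)\big((|z|^2+\eps^4\tilde\varrho)^{1/2}+\psi\big)} .
\]
Since $\Lambda^{-4}\le\eps^4\le|z|^2$, the $m$-th derivatives of this function are at most $C\eps^4r^{-m}$. In particular, $\Lambda^{-2}\ddb\phi_\infty$ and $G^\eps$ are uniformly equivalent on $\mathcal A$, to all orders at scale $r$.

Third, on $\mathcal A$ the quantity $\varrho(\hat z)$ is comparable to $\Lambda$, and $|\hat z|^{1/2}$ to $\Lambda r$. Theorem \ref{Li} with $\sigma=\frac12$ gives
\begin{equation}\label{phiprime}
|\nabla^m(\Lambda^{-2}\phi')|\le C\Lambda^{-5/2}r^{-m}=C\eps^{10/3}r^{-m}.
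\end{equation}
Adding these estimates and using $r\ge\eps$, we find that $h_2=g^*-G^\eps$ satisfies
\begin{equation}\label{h2}
|\nabla^mh_2|\le C\eps^{10/3}r^{-2-m}\le C\eps^{1/3}r^{1-m}\quad\text{on }\mathcal A,\qquad m=0,1,2 .
\end{equation}

\emph{Step 3: gluing over the base.} Let $\chi(w)$ be a cutoff function equal to $1$ for $|w|\le1$ and to $0$ for $|w|\ge2$. Use the metric $g^*$ for $|w|\le1$, the metric $G^\eps+h_1$ outside the discs $\{|w|<2\}$, and
\[
g=G^\eps+(1-\chi)h_1+\chi h_2\qquad\text{on }\mathcal A .
\]
We have $|\nabla\chi|\le C$, $|\nabla^2\chi|\le C/r$ and $|\Rm_{G^\eps}|\le Cr^{-2}$. By \eqref{h1} and \eqref{h2}, the right side of \eqref{quad} is at most $C\eps^{2/3}$ for each of $h_1$, $h_2$ and $(1-\chi)h_1+\chi h_2$. The commutator of $D\Ric$ with $\chi$, applied to $h_j$, is bounded by
\[
C\big(|\nabla\chi||\nabla h_j|+|\nabla^2\chi||h_j|\big)\le C\eps^{1/3}.
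\]
It follows that
\[
\big|\Ric_g-(1-\chi)\Ric_{G^\eps+h_1}-\chi\,\Ric_{g^*}\big|\le C\eps^{1/3}.
\]
Thus $|\Ric_g|\le\eta+o(1)$ on all of $\{r\le4\}\subset\NN_\eps$ as $\eps\to0$.

\emph{Step 4: gluing to the flat orbifold.} Pull $g$ back to $B\times\{1\le r\le3\}$ by \eqref{emb}. We claim that it converges smoothly to the flat product metric as $\eps\to0$. Over $K$, the tensor $h_1$ vanishes on this set for small $\eps$, and $G^\eps$ converges by Lemma \ref{family}(2). Over $\{|w|\le2\}$, the embedding \eqref{emb} converges smoothly to the inclusion into $\C\times\C^3$. The potential \eqref{pot} converges smoothly to $\frac12|w|^2+|x|$, because \eqref{phiprime} holds on this set too. So $g^*$ converges, and the claim follows.

Interpolate between $g$ and the flat metric on $\{1\le r\le2\}$ with a fixed cutoff function. The Ricci tensor there tends to zero. For small $\eps$ we obtain a metric on $M_0$ with $|\Ric|\le2\eta$, which equals the flat metric of $X$ outside the sixteen regions $\{r\le2\}$.

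This fixed flat part gives the lower volume bound. Each hypersurface $\{r=3\}$ lies in it and has mean curvature $1$. Since $\Ric\ge-2\eta$, mean curvature comparison shows that every point enclosed by this hypersurface is within distance $6$ of it. This gives the diameter bound.
\end{proof}

\subsection{Completion of the proof}
Let $M_1\to M_0$ be the double cover induced by $T^2\to B$, with deck transformation $\iota$. By Lemma \ref{top}, $\pi_1(M_1)=\Z^2$ and $\chi(M_1)=-4$. The involution $\iota$ has eigenvalues $1$ and $-1$ on $H^1(M_1;\R)$. Define
\[
M=\begin{cases}M_1\times T^{n-6},& b=n-4,\\[2pt] (M_1\times T^{n-6})/(\iota\times\tau),&1\le b\le n-5,\end{cases}
\]
where $\tau$ is the identity on $b-1$ circle factors and a reflection on the others. Then $b_1(M)=b$. Proposition \ref{six}, with a fixed flat metric on $T^{n-6}$, gives (1) after rescaling. For $n=6$, $M$ is $M_0$ or $M_1$, so $\chi(M)\neq0$.

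To prove (2), let $\xi$ be a nonzero class in $H^1(B;\Z)$. We use the same letter for its pullback to $M$ and to covers of $M$; these pullbacks are nonzero. Suppose that a finite cover $M'$ fibers over $T^{b_1(M')}$. The bundle map has finite-index image on $\pi_1$, so it is injective on $H^1(\,\cdot\,;\Q)$, and hence an isomorphism there. Composing it with a linear map to the circle, we see that a nonzero multiple of $\xi$ is represented by a fiber bundle $M'\to S^1$.

The same is then true on every finite cover of $M'$. Choose one of the form $M_2\times T$, where $M_2$ is a finite cover of $M_1$ and $T$ is a torus. The infinite cyclic cover determined by $\xi$ is $\hat M_2\times T$, with $\hat M_2$ an infinite cyclic cover of $M_2$. It is homotopy equivalent to a component of the fiber, which is a compact ANR. So $H_*(\hat M_2;\Q)$ is finite-dimensional. Let $t$ generate the deck group. The exact sequence
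\[
\cdots\to H_j(\hat M_2;\Q)\xrightarrow{\,t-1\,}H_j(\hat M_2;\Q)\to H_j(M_2;\Q)\to\cdots
\]
then gives $\chi(M_2)=0$. But $\chi(M_2)$ is a positive multiple of $\chi(M_1)=-4$. This contradiction proves Theorem \ref{A}. \qed

\section{Proof of Theorem \ref{B}}\label{sec:B}

Let $N=N^n$ be as in Theorem \ref{glue}(2). Scale the metric given there so that the boundary is a unit sphere, and let $\nu>0$ be a lower bound for its principal curvatures. The following is a form of \cite[Lemma 2.1]{CoN13}. We include the short proof.

\begin{lem}\label{path}
Let $h_\lambda$, $0\le\lambda\le1$, be a smooth family of metrics on $S^{n-1}$, all of the same volume, with $\Ric>n-2$. Suppose that $h_0$ is round of radius $a<\nu/2$. Then $N\setminus\{\mathrm{pt}\}$ has a complete metric with $\Ric\ge0$ which, outside a compact set, is isometric to the exterior of a ball in the cone over $h_1$.
\end{lem}

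\begin{proof}
By Moser's lemma we may assume that the volume form of $h_\lambda$ is independent of $\lambda$. Choose $\kappa\in(0,1)$ with $\Ric_{h_\lambda}>(n-2)(1+\kappa)^2$ for all $\lambda$. Let $\mu$ be a smooth function equal to $1+\kappa$ on $(-\infty,0]$ and to $1$ on $[3,\infty)$, with $\mu'<0$ on $(0,3)$. Let $\lambda\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For large $T$, put
\[
\varphi(r)=\int_0^r\mu\Big(\frac{\log x}T\Big)dx,\qquad g=dr^2+\varphi^2h_{\lambda(\log r/T)} .
\]
Then $r\le\varphi\le2r$. Where $\lambda$ is constant, $g$ is a warped product with $\Ric\ge0$, and $\Ric>0$ if also $\varphi''<0$.

On $\{1\le\log r/T\le2\}$ we have $\varphi''\le-c/(Tr)$. The shape operator of the level sets of $r$ is $\varphi'/\varphi$ plus a trace-free term of size at most $C/(Tr)$. For unit vectors $e$ tangent to the level sets, the Riccati, Codazzi and Gauss equations give
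\[
r^2\Ric(\partial_r,\partial_r)\ge\frac cT-\frac C{T^2},\qquad r^2|\Ric(\partial_r,e)|\le\frac CT,\qquad r^2\Ric(e,e)\ge c-\frac CT .
\]
So $\Ric>0$ there when $T$ is large.

For $r\ge e^{3T}$, $g$ is the cone over $h_1$, with $r$ shifted by a constant. The level set $r=e^{T/2}$ is round. The product of its radius and its principal curvature is $a\varphi'\le2a<\nu$. By Theorem \ref{glue}(1), we can replace its interior with a scaled copy of the punctured $N$.
\end{proof}

Let $B$ be a closed flat manifold of dimension $n-2$ with $b_1(B)=b$, for instance the mapping torus of a suitable diagonal matrix with entries $\pm1$ acting on $T^{n-3}$. Scale it so that its injectivity radius exceeds $1$. Put
\[
M=(B\times S^2)\,\#\,N .
\]
Then $b_1(M)=b$. An infinite cyclic cover of a finite cover of $M$ has infinitely many connected summands $N$, so its second Betti number is infinite. This proves (2).

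To prove (1), fix $\alpha\in(0,1)$ with $2(2\alpha)^{1/(n-1)}<\nu$. Fix a smooth nonincreasing function $\sigma$ equal to $1$ on $(-\infty,0]$ and to $\alpha$ on $[1,\infty)$. Given $\delta$, we shall choose $\eta$ small, then $L$ large, and then $\tau_0$ small. Constants $C$ are independent of these parameters.

\emph{Step 1: a smoothed edge.} Put
\[
c_0(x)=\int_0^x\sigma\Big(\frac{\log y}L\Big)dy,\qquad F(\tau,\rho)=\tau\,c_0(\rho/\tau)\qquad(\tau>0,\ \rho\ge0).
\]
The function $F$ is concave, equals $\rho$ for $\rho\le\tau$, and satisfies $\alpha\rho\le F\le\min\{\rho,\alpha\rho+\tau e^L\}$. With $x=\rho/\tau$,
\[
\partial_\tau F=c_0(x)-xc_0'(x)=-\int_0^xy\,c_0''(y)\,dy ,\qquad\text{so}\qquad 0\le\frac{\tau\,\partial_\tau F}{F}\le\frac CL .
\]
Assume $\tau_0e^L<1$. Extend $F(\tau_0,\rho)$ from $[0,2]$ to a smooth concave function $c(\rho)$ on $[0,6]$ with $c(6-\rho)=c(\rho)$. Then $d\rho^2+c^2d\theta^2$ is a metric of nonnegative curvature on $S^2$. Its diameter is bounded above and its area is bounded below, independently of the parameters. Give $B\times S^2$ the product metric.

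\emph{Step 2: from the product to a cone.} Let $t\in\R^{n-2}$ be flat coordinates about a point of $B$, and put $r=(|t|^2+\rho^2)^{1/2}$. Fix a smooth positive function $\vartheta(r)$ equal to $r$ for $r\le\frac12$ and to $1$ near $[1,\infty)$. On $\{0<r\le1\}$, replace the metric by
\[
|dt|^2+d\rho^2+c^2d\theta^2,\qquad c=F(\tau,\rho),\quad\tau=\tau_0\vartheta(r).
\]
This metric is flat near $\rho=0$, and hence smooth. Since $F$ is concave and $\rho$ is linear, on the flat half-space we have
\begin{equation}\label{hess}
\Hess c\le\partial_\tau F\,\Hess\tau\le\frac{C}{Lr^2}\,c .
\end{equation}
The Ricci tensor is $-\Hess c/c$ on the half-space and $-\Delta c/c$ on the circle, with no mixed terms. So $\Ric\ge-C/(Lr^2)$.

For $r\le\frac12$, the function $c=F(\tau_0r,\rho)$ is homogeneous of degree one. So is $c_\lambda=\lambda c+(1-\lambda)\rho$ for $0\le\lambda\le1$, and $c_\lambda$ also satisfies \eqref{hess}. Thus the metric with warping function $c_\lambda$ is the cone over a smooth metric $g_\lambda$ on $S^{n-1}$, and
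\[
\Ric_{g_\lambda}\ge n-2-C/L .
\]
The metric $g_0$ is the unit round metric. The volumes $V_\lambda$ of $g_\lambda$ satisfy $V_1\le V_\lambda$ because $c\le\rho$. For small $\tau_0$ we also have $V_1\le2\alpha V_0$.

\emph{Step 3: a strictly positive cone.} On $\{r\le\frac12\}$, replace $dr^2+r^2g_1$ by $dr^2+\varphi(r)^2g_1$. Here $\varphi=(1-\eta)r$ for $r\le\frac14$, $\varphi=r$ near $\frac12$, and $\|\varphi-r\|_{C^2}\le C\eta$. The warped product formulas give $\Ric\ge-C(\eta+1/L)$ on $\{r\ge\frac14\}$. The metrics
\[
h_\lambda=(1-\eta)^2\,(V_1/V_\lambda)^{2/(n-1)}g_\lambda
\]
all have the same volume. They satisfy $\Ric>n-2$ when $L$ is large in terms of $\eta$. The metric $h_0$ is round, of radius at most $(2\alpha)^{1/(n-1)}<\nu/2$, and $\{r\le\frac14\}$ is a ball in the cone over $h_1$.

Replace a neighborhood of the vertex by a scaled copy of the manifold in Lemma \ref{path}. We obtain a metric on $M$ with $\Ric\ge-C(\eta+1/L)$. Nothing was changed outside $\{r\le1\}$, which gives the volume bound. The radial curves in $\{\frac14\le r\le1\}$ have unit speed. By mean curvature comparison, every point enclosed by $\{r=\frac14\}$ is within distance $\frac14$ of it. So the diameter is bounded as well, and Theorem \ref{B} follows by rescaling. \qed

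\section{Proof of Proposition \ref{pos}}\label{sec:pos}

Suppose that $M_i$ satisfy the hypotheses with $\delta_i\to0$ and $b_1(M_i)=b$, and that the Albanese map of $M_i$ is not a submersion at $p_i$. Let $\theta^1,\dots,\theta^b$ be harmonic $1$-forms on $M_i$, orthonormal in $L^2$ for the normalized volume. By Bochner's formula, the average of $|\nabla\theta^a|^2$ is at most $\delta_i$. The mean value and Poincar\'e inequalities then show that $|\theta^a|\le C(n)$, and that the average of $|\langle\theta^a,\theta^{a'}\rangle-\delta_{aa'}|$ tends to zero.

On the universal cover $\tilde M_i$ we have $\theta^a=du^a$ with $u^a$ harmonic. By the covering lemma \cite[Lemma 1.6]{KW11}, $u=(u^1,\dots,u^b)$ is an almost splitting map on every ball of fixed radius, with error tending to zero. So by \cite{CC96}, a subsequence of $(\tilde M_i,\tilde p_i)$ converges to a noncollapsed limit which splits off $\R^b$.

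In a noncollapsed limit, a point with a tangent cone splitting off $\R^{n-1}$ is regular \cite{CC97}. Under a two-sided Ricci bound, splitting off $\R^{n-3}$ suffices \cite{CN15}. In both cases the limit of $\tilde p_i$ is regular. Hence, for any $\eta>0$ there is $r>0$ such that $B_r(\tilde p_i)$ is $\eta r$-close to a Euclidean ball for large $i$.

By volume convergence and volume comparison, all smaller balls near $\tilde p_i$ are then also close to Euclidean balls, relative to their radii. For small $\eta$, an almost splitting map on such a ball has full rank at the center \cite[Theorem 1.5]{HH24}. So $du$ has rank $b$ at $\tilde p_i$, a contradiction. Thus the Albanese map is a submersion, and Ehresmann's lemma completes the proof. \qed

\section{The generalized Reifenberg condition and proof of Theorem \ref{C}}\label{sec:GRC}

A ball $B_s(p)$ is \emph{$(\delta,k)$-Euclidean} if it is $\delta s$-close to a ball of radius $s$ in some product $\R^k\times Z$. Let $\Phi_0(\delta)\to0$ as $\delta\to0$. A manifold satisfies the \emph{$(\Phi_0,1;1,0)$-generalized Reifenberg condition} if, whenever a ball of radius at most $1$ is $(\delta,k)$-Euclidean with $k\ge1$, all smaller concentric balls are $(\Phi_0(\delta),k)$-Euclidean. Such persistence holds locally under a lower sectional curvature bound, by Toponogov's theorem \cite[Proposition 5.6]{HH24}.

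The idea of the example is to place the obstruction to fibering at a cone point, where the manifold has no splitting to lose although its cover does.

\emph{Step 1: an open manifold with $\Ric>0$.} On $\R^3\times S^1$ consider $dr^2+\varphi^2g_{S^2}+u^2dt^2$, where
\[
\varphi=\tfrac12(r+\operatorname{arsinh}r),\qquad u'=-\frac{\eta\,r^3}{(1+r^2)^{3/2}\varphi^2},\qquad u(\infty)=1 .
\]
This metric is smooth, and its Ricci eigenvalues are
\[
-\frac{2\varphi''}\varphi-\frac{u''}u,\qquad -\frac{\varphi''}\varphi+\frac{1-\varphi'^2}{\varphi^2}-\frac{\varphi'u'}{\varphi u},\qquad -\frac{(\varphi^2u')'}{\varphi^2u}.
\]
We have $-\varphi''/\varphi\ge\frac12(1+r^2)^{-3/2}$ and $|u''|\le C\eta(1+r^2)^{-3/2}$. So all three eigenvalues are positive for a fixed small $\eta>0$.

Make a small ball $D$ round by Theorem \ref{glue}(3). Take the product with a small $S^2(\mu)$, and replace $D\times S^2$ by $S^3\times D^3$ using Theorem \ref{glue}(4). We obtain a fixed $6$-manifold $W$ with $\Ric>0$. Extend $r$ continuously over the inserted piece. Then $\sec_W\ge-C(1+r)^{-2}$.

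\emph{Step 2: closing up.} Scale $W$ by a small factor $\ell$, and let $r$ be the rescaled radial function. On $\{1\le r\le2\}$, the functions $\ell\varphi(r/\ell)$ and $u(r/\ell)$ converge smoothly to $r/2$ and $1$ as $\ell\to0$. Interpolate to these limits. Then close up the three-dimensional factor with a fixed concave warping function.

This gives metrics $F_\ell$ on a closed $6$-manifold $F$, with bounded diameter and
\begin{equation}\label{sec}
\Ric\ge-o(1),\qquad \sec\ge-C(r+\ell)^{-2}.
\end{equation}
They converge to a $3$-sphere $Y$ which is isometric near $r=0$ to the cone over $S^2(\frac12)$.

The manifold $F$ is obtained from $S^3\times S^1\times S^2$ by one surgery, and $\pi_1(F)=\Z$. Let $A$ be the complement in $S^3\times\R$ of the infinitely many lifts of $D$. The infinite cyclic cover $\hat F$ is $A\times S^2$ with a copy of $S^3\times D^3$ attached along each boundary component. By Mayer--Vietoris, $H_3(A)$ injects into $H_3(\hat F)$. So $b_3(\hat F)=\infty$.

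Choose $\ell_i\to0$, and $\lambda_i\to0$ so slowly that $\lambda_iF_{\ell_i}$ has $\Ric\ge-1$. Put $M_i=\lambda_iF_{\ell_i}\times N$. A bundle map $M_i\to N$ which is a good Gromov--Hausdorff approximation is null-homotopic on $F$ and has degree $\pm1$ on $N$. Its fiber is therefore homotopy equivalent to $F\times\R$. The fiber has $b_1=1$, and it cannot fiber over a circle since $b_3(\hat F)=\infty$. This proves (2).

\emph{Step 3: persistence of splitting.} Balls of radius at most $1$ in $M_i$ are, up to scale, balls in $F_{\ell_i}\times\R$. Suppose that no $\Phi_0$ exists. Then there are $\eps>0$, an integer $k$, and balls $B_{s_j}(p_j)\subset F_{\ell_j}\times\R$ which are $(\delta_j,k)$-Euclidean with $\delta_j\to0$, each having a smaller concentric ball which is not $(\eps,k)$-Euclidean. Because of the factor $\R$, we have $k\ge2$. Put $d_j=r(p_j)+\ell_j$. After passing to a subsequence, there are two cases.

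Suppose that $s_j/d_j$ is bounded. By \eqref{sec}, $\sec\ge-Cs_j^{-2}$ on $B_{cs_j}(p_j)$ for some fixed $c>0$. Concentric balls of radius comparable to $s_j$ are $(o(1),k)$-Euclidean by restriction. All smaller ones are $(o(1),k)$-Euclidean by the lower curvature bound. This is a contradiction.

Suppose that $s_j/d_j\to\infty$. Rescale by $s_j^{-1}$. A subsequence converges to $\R\times Z$, where $Z$ is the cone over $S^2(\frac12)$ based at its vertex, a rescaled copy of $Y$ based at its cone point, or a single point. In none of these cases does the tangent cone at the base point split off $\R^2$. This contradicts $k\ge2$ and $\delta_j\to0$, and completes the proof of Theorem \ref{C}. \qed

\end{document}
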